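\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\MN}{\mathbb M_N}
\newcommand{\FF}{\mathfrak F}
\newcommand{\hh}{\mathfrak h}
\newcommand{\CA}{\mathcal A}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CS}{\mathcal S}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hol}{hol}

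\title{Stationary Master Fields for Three-Dimensional Gauge Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the stochastic master field proposed by Greensite and Halpern for two continuum gauge theories at small 't Hooft coupling: Yang--Mills on the three-sphere, and Yang--Mills--Higgs with $N$ flavours on $\R^3$. The master field is a stationary solution of the renormalised Langevin equation driven by free white noise. We prove that the $U(N)$ dynamic survives for a time that is stretched-exponential in $N$, and that it converges strongly to this field as $N$, the time and (for the second model) the volume tend to infinity together. Wilson loops at positive flow time have an expansion in $N^{-2}$ to all orders, whose coefficients are analytic in a common disc of couplings. The Yang--Mills--Higgs field is Euclidean invariant, clusters exponentially and is not semicircular.
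\end{abstract}

\tableofcontents

\section{Introduction}

Since the work of 't Hooft \cite{tH74}, $U(N)$ gauge theory has been expected to simplify as $N\to\infty$. Expectations should expand in powers of $N^{-2}$, and the leading term should be described by a single operator-valued connection, the \emph{master field}. In the continuum, this has been established for pure Yang--Mills theory in two dimensions, where the measure is exactly solvable.

Greensite and Halpern \cite{GH83} proposed a construction that does not rely on solvability: drive the Langevin equation by the large $N$ limit of the noise, and let the time tend to infinity. They checked this in perturbation theory. Douglas \cite{Dou95} formulated the proposal in free probability and carried it out for the one-matrix model. Whether stochastic quantisation yields large $N$ results for Yang--Mills in three dimensions is among the open problems listed in \cite[Sec.~4]{Che22}.

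There are two obstacles. The equation is singular, and the pathwise estimates used to solve it deteriorate with $N$. Moreover, these estimates are local in time, while the master field is a stationary object. In this article we overcome both obstacles at small coupling. We first solve the equation, for all times, in a Banach algebra of Wick kernels that does not depend on $N$. The moments of any element of this algebra are dominated by those of a single GUE matrix. This gives an approximate matrix solution whose error is so small that Newton's method converges, in spite of the polynomial losses in the pathwise estimates.

\subsection{Matrix and Free White Noise}

Given a separable real Hilbert space $\hh$, let $(\xi_N(h))_{h\in\hh}$ be centred, jointly Gaussian Hermitian matrices with
\[
\E\,\xi_N(h)_{ab}\,\xi_N(h')_{cd}=N^{-1}\langle h,h'\rangle\,\delta_{ad}\delta_{bc}\;.
\]
We equip the matrix algebra $\MN$ with the operator norm and the normalised trace $\tr$. The counterpart at $N=\infty$ is the semicircular family $\xi_\infty(h)$, which generates a $C^*$-algebra $\CA$ with a faithful trace $\tau$. When $\hh$ is an $L^2$ space over space-time, these are white noises. We write $\xi_N^\eps$ for their mollifications at scale $\eps$.

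\subsection{Main Results}

Throughout, $d\in\{2,3\}$. We start the dynamic from the classical vacuum at time $-S$ and switch off the noise at time $0$. For $t>0$ the solution then follows the deterministic gradient flow, up to a gauge transformation. This flow is the usual regularisation of Wilson loops in three dimensions \cite{NN06,Lus10,CC24,CCHS24}.

\subsubsection{Yang--Mills on the Sphere}

The Langevin equation with DeTurck term and 't Hooft coupling $\lambda^2$ reads
\begin{equation}\label{eq:YM}
\partial_tA=-d_A^*F_A-d_Ad^*A+\mathbf 1_{t\le0}\big(i\lambda\xi_N^\eps+C_N^\eps(A)\big)\;,\qquad A(-S)=0\;.
\end{equation}
Here $A$ is an anti-Hermitian one-form and $C_N^\eps$ is the counterterm of Definition~\ref{def:ct}.

\begin{theorem}\label{thm:YM}
Consider \eqref{eq:YM} on the unit sphere $S^d$. There are $\lambda_0,c>0$ such that the following holds for $0<\lambda\le\lambda_0$. For $N=S=\infty$, the equation has solutions that converge in operator norm, as distributions, when $\eps\downarrow0$. Their limit $A_\infty$ has a rotation invariant law and is stationary for $t<0$.

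If $2\le S\le\exp(N^{1/5})$, the limit $A_N$ of the matrix solutions as $\eps\downarrow0$ exists on $[-S,S]$ on an event $\Omega_N$ of probability $1-O(e^{-cN^{1/4}})$. For every smooth loop $\Gamma$, $t>0$ and $h\ge1$,
\[
\E\big[\mathbf 1_{\Omega_N}\tr\hol_\Gamma A_N(t)\big]=\sum_{g<h}N^{-2g}W_g+O\big(N^{-2h}+e^{-cS}\big)\;,\qquad W_0=\tau\big(\hol_\Gamma A_\infty(t)\big)\;.
\]
The $W_g$ do not depend on $N$ or $S$ and are analytic in $|\lambda|<\lambda_0$. All conclusions of Theorem~\ref{thm:main} hold.
\end{theorem}

\subsubsection{The Yang--Mills--Higgs Model}

Let $\Phi$ take values in $\MN$, with the gauge group acting on the left. For $v,\beta>0$, consider the energy
\[
\mathcal E=\int\tfrac12|F_A|^2+\tfrac12|d_A\Phi|^2+\tfrac\beta4|\Phi^*\Phi-v^2|^2\;,\qquad |Y|^2=\operatorname{Tr}Y^*Y\;.
\]
We use the DeTurck term of the 't Hooft--Feynman gauge, $\omega=d^*A-\frac v2(\Phi-\Phi^*)$, and study
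\begin{equation}\label{eq:YMH}
\partial_t(A,\Phi)=-\nabla\mathcal E+(-d_A\omega,\omega\Phi)+\mathbf 1_{t\le0}\big(\lambda\xi_N^\eps+C_N^\eps\big)\;,\qquad (A,\Phi)(-S)=(0,v)\;.
\end{equation}
The last term acts on the Hermitian variables $X=(-iA,\sigma,\sigma')$, where $\Phi=v+\sigma+i\sigma'$.

\begin{theorem}\label{thm:YMH}
The conclusions of Theorem~\ref{thm:main} hold for \eqref{eq:YMH} on $\R^d$ and on the tori of side $L\ge1$, with constants independent of $L$. The master field on $\R^d$ is Euclidean invariant, clusters exponentially and, for small $\lambda\ne0$, is not semicircular. It is the strong limit of the matrix dynamic on the torus whenever $N,S,L\to\infty$ with $S,L^d\le\exp(N^{1/5})$. The expansion \eqref{eq:genus} holds with the coefficients of $\R^d$, up to an additional error $O(e^{-cL})$.
\end{theorem}

\subsubsection{General Results}

Both equations have the form
\begin{equation}\label{eq:main}
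(\partial_t-\CL)X=\mathbf 1_J\,\CN(X)+\mathbf 1_I\big(\lambda\xi_N^\eps+C_N^\eps(X)\big)\;.
\end{equation}
We take either $I=[-S,0]$ and $J=[-S,S]$ with $S\in[2,\infty]$, or $I=J=\R$. Solutions are mild solutions on $J$, with zero initial condition when $S<\infty$.

\begin{assumption}\label{ass}
The space $M$ is a complete $d$-manifold with constant curvature and positive injectivity radius. The field $X$ is an algebra-valued section of $E=T^*M\oplus\R^k$, and $\CL=\nabla^i\nabla_i-B_0$ with $B_0$ parallel and symmetric. The nonlinearity $\CN$ preserves self-adjointness. It is a sum of monomials of the types $X\nabla X$, $(\nabla X)X$, $XX$ and $XXX$, with parallel coefficient tensors. Finally, for some $\theta>0$, the kernel $G$ of $e^{t\CL}$ satisfies
\begin{equation}\label{eq:decay}
\sup_{t>0,\,x}\int_M|G_t(x,y)|\,e^{\theta(t+\dist(x,y))}\,dy<\infty\;.
\end{equation}
\end{assumption}

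An \emph{observable} is a noncommutative polynomial in smeared fields $X(\psi)$, in values $X(t,x)$ with $t>0$, and in holonomies along smooth paths at times $t>0$. Here $\psi$ is smooth and compactly supported, and the connection is $i$ times the $T^*M$ component of $X$. When $I=\R$ we only allow smeared fields. We always take $S$ so large that the observable is supported in the interior of $J$, and write $O_{N,S}$ for its value in the limit $\eps\downarrow0$.

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass}, there are $\lambda_0,c>0$ such that the following hold for $0<\lambda\le\lambda_0$.
\begin{enumerate}
\item For $N=\infty$, equation \eqref{eq:main} has bounded solutions on $J$ whose observables converge in norm as $\eps\downarrow0$. The limit for $I=J=\R$, which we call the master field, is stationary. Its law is invariant under the isometries that preserve the equation, and it agrees for $t<0$ with the limit for $S=\infty$. Moreover $\|O_{\infty,S}-O_{\infty,\infty}\|\lesssim e^{-cS}$.
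\item Let $M$ be compact and $S,\vol M\le\exp(N^{1/5})$. There is an event $\Omega_N$ with $\mathbf P(\Omega_N^c)\lesssim e^{-cN^{1/4}}$ on which, as $\eps\downarrow0$, the matrix solutions exist on $J$ with probability tending to one and their observables converge in probability.
\item If $N,S\to\infty$ subject to this constraint, then $\tr O_{N,S}\to\tau(O_{\infty,\infty})$ and $\|O_{N,S}\|\to\|O_{\infty,\infty}\|$ in probability.
\item Under the same constraint, for observables $O^1,\dots,O^k$ and every $h\ge1$,
\begin{equation}\label{eq:genus}
\E\Big[\mathbf 1_{\Omega_N}\prod_i\tr O^i_{N,S}\Big]=\sum_{g<h}N^{-2g}W_g+O\big(N^{-2h}+e^{-cS}\big)\;.
\end{equation}
The $W_g$ are independent of $N$ and $S$, analytic in $|\lambda|<\lambda_0$ and bounded by $C^{g+1}(2g)!$. One has $W_0=\prod_i\tau(O^i_{\infty,\infty})$.
\item If $O$ and $O'$ are translates of two fixed observables at spatial distance $R$, then
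\begin{gather*}
|\tau(O_{\infty,S}O'_{\infty,S})-\tau(O_{\infty,S})\tau(O'_{\infty,S})|\lesssim e^{-cR}\;,\\
|\mathrm{Cov}(\mathbf 1_{\Omega_N}\tr O_{N,S},\mathbf 1_{\Omega_N}\tr O'_{N,S})|\lesssim N^{-2}e^{-cR}+e^{-cN^{1/4}}\;.
\end{gather*}
\end{enumerate}
The constants depend on $M$ only through its curvature, a lower bound on its injectivity radius, and the constants in \eqref{eq:decay}.
\end{theorem}

\begin{remark}
As in \cite{GH83}, the master field is defined by the dynamic. We do not identify it with the limit of a Gibbs measure. The counterterms contain free finite constants, and our results hold for every choice of them, with $\lambda_0$ depending on the choice. For the standard DeTurck term on the torus, exactly one value of the finite mass of $A$ gives a gauge covariant dynamic \cite{CCHS24,CS26}. We do not prove the analogous statement on the sphere or for the gauge in \eqref{eq:YMH}.
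\end{remark}

\subsection{Past Work and Related Literature}

The two-dimensional Yang--Mills master field was constructed on the plane by L\'evy \cite{Lev17} and on the sphere by Dahlqvist and Norris \cite{DN20}; see \cite{Dah26} for other surfaces. In higher dimensions, rigorous results concern a fixed lattice at strong coupling \cite{Cha19,SZZ23,Lem26}. The summation of renormalised planar series goes back to 't Hooft and Rivasseau \cite{tH82,Riv84}, who do not compare the sum with a theory at finite $N$. We know of no earlier construction of a stationary master field for a continuum gauge theory in three dimensions.

For fixed $N$, Chandra, Chevyrev, Hairer and Shen \cite{CCHS22,CCHS24} constructed the Langevin dynamic on the torus up to a possible blow-up time. It was recently used to build the two-dimensional Yang--Mills--Higgs measure \cite{BCHZ26}. Large $N$ limits of Langevin equations are known for finitely many matrices \cite{GS09,WY26} and for vector-valued fields \cite{SSZZ22}.

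Chandra, Hairer and Peev \cite{CHP25} developed a local solution theory for singular equations with free noise, and also solved free $\Phi^4_2$ globally at small coupling. We use their Fock space algebra, which records each Wick contraction separately, and their observation that a weighted $\ell^1$ norm on Wick kernels controls operator insertions. Our norm is chosen so that it also controls matrices of finite size.

The fixed-point problem of Section~\ref{sec:fp} is a version of the renormalisation group approaches of Kupiainen \cite{Kup16} and Duch \cite{Duc21}. The induction in Section~\ref{sec:stoch} follows the flow equation method of \cite{Pol84,Duc21}. The idea of expanding to a growing order and inverting the linearisation through estimates on its powers appears in the work of Deng and Hani on wave turbulence \cite{DH23}.

\subsection{Outline of the Paper}

Section~\ref{sec:alg} introduces the algebra $\FF$. Section~\ref{sec:fp} rewrites the equation as a fixed-point problem over an arbitrary Banach algebra, and Section~\ref{sec:stoch} estimates the coefficients of this problem. We solve it in $\FF$ in Section~\ref{sec:master} and transfer the solution to $\MN$ in Section~\ref{sec:finite}. The two examples are treated in Section~\ref{sec:ex}.

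\subsection{Notations and Conventions}

We write $z=(t,x)$ and $D=d+2$. Balls in space-time are parabolic. For a function $\phi$ and a distribution $f$, we set
\[
|\phi|_{q,\mu}=\max_{2a+b\le q}\mu^{2a+b}\sup\|\partial_t^a\nabla^b\phi\|\;,\qquad \|f\|_{-q,\mu}=\sup_\psi\|f(\psi)\|\;.
\]
The last supremum runs over scalar test sections that are supported in a ball of radius $\mu$ and satisfy $|\psi|_{q,\mu}\le\mu^{-D}$. By a partition of unity, $\|f\|_{-q,\mu}\lesssim\|f\|_{-q,\nu}$ for $\nu\le\mu$.

We fix a length $\ell$ that is small compared to $1$ and to the injectivity radius, and set $\mu_j=2^{-j}\ell$. The space $\hh$ contains $L^2(\R\times M;E)$. For $\eps\le\ell$ we put $\xi_N^\eps(z)=\xi_N(\rho_z^\eps)$. Here $\rho^\eps_z(z')$ is parallel transport multiplied by $\eps^{-D}\rho((t-t')/\eps^2,\dist(x,x')^2/\eps^2)$, for a smooth profile $\rho$ that is supported in the unit ball and has mass one in flat space.

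\section{Wick Kernels and the Algebra $\FF$}\label{sec:alg}

For a finite set $U$, let $\FF_U$ consist of the families $x=(x_\pi)$ indexed by the partial pairings $\pi$ of $U$, where $x_\pi$ lies in the Hilbert tensor power $\hh_{\mathbb C}^{\otimes(U\setminus\pi)}$. We set $|x|=\max_\pi\|x_\pi\|$.

A partial pairing of $U\sqcup U'$ splits uniquely into $\pi$, $\pi'$ and a set of pairs joining $U$ to $U'$. We define the corresponding component of $x\star x'$ by contracting $x_\pi\otimes x'_{\pi'}$ along the joining pairs. This product is associative and does not refer to any ordering. By the Cauchy--Schwarz inequality, $|x\star x'|\le|x||x'|$.

\begin{definition}
Write $\FF_n=\FF_{\{1,\dots,n\}}$. The Banach algebra $\FF$ consists of the sums $y=\sum_ny_n$, $y_n\in\FF_n$, with $\|y\|=\sum_n6^n|y_n|<\infty$. Multiplication is $\star$ followed by concatenation. The involution reverses the order and conjugates the kernels. We call $n$ the length of $y_n$.
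\end{definition}

Given $x\in\FF_n$ and a way of interleaving $m$ slots with $1,\dots,n$, we obtain in the same way an insertion $x[y^1,\dots,y^m]\in\FF$. It satisfies
\begin{equation}\label{eq:insert}
\|x[y^1,\dots,y^m]\|\le6^n|x|\prod_i\|y^i\|\;.
\end{equation}

Let $\mathsf c=N^{-1}\sum_{a,b}e_{ab}\otimes e_{ba}$ be the covariance of a GUE matrix. For $x\in\FF_U$, define a random element of $\MN^{\otimes U}$ by
\[
\Xi_N(x)=\sum_\pi\mathsf c^{\otimes\pi}\otimes{:}\xi_N^{\otimes(U\setminus\pi)}{:}(x_\pi)\;,
\]
where the Wick product is taken entrywise. The product formula for Wick polynomials says that $\Xi_N(x\star x')=\Xi_N(x)\otimes\Xi_N(x')$. Multiplying the tensor factors in order, we get a $*$-homomorphism $\ev_N$ from elements of finite length to random matrices, and
\begin{equation}\label{eq:evins}
\ev_N\big(x[y^1,\dots,y^m]\big)=\Xi_N(x)[\ev_Ny^1,\dots,\ev_Ny^m]\;.
\end{equation}
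On the right, the matrices are inserted between the tensor factors before multiplying.

We set $n_*=2\lceil N^{1/4}\rceil$ and write $\bar y=\sum_{n\le n_*}y_n$. We may and do assume that $N$ is large.

\begin{proposition}\label{prop:ev}
\begin{enumerate}
\item If $p$ is even and $y$ has length at most $N/p$, then
\begin{equation}\label{eq:dom}
\|\ev_Ny\|_{L^p(\Omega;\MN)}\le N^{1/p}\sum_n2^{-n}\|y_n\|\;.
\end{equation}
\item There is a contractive $*$-homomorphism $\ev_\infty\colon\FF\to\CA$ that maps $h\in\hh\subset\FF_1$ to $\xi_\infty(h)$, such that $\|\ev_N\bar y\|\to\|\ev_\infty y\|$ and $\tr\ev_N\bar y\to\tau(\ev_\infty y)$ in probability.
\item There are multilinear forms $\langle\,\cdot\,\rangle_g$ on $\FF^k$, of norm at most $C^g(2g)!$, such that
\[
\E\prod_i\tr\ev_N\bar y^i=\sum_{g<h}N^{-2g}\langle y^1,\dots,y^k\rangle_g+O\Big(N^{-2h}\prod_i\|y^i\|\Big)
\]
and $\langle y^1,\dots,y^k\rangle_0=\prod_i\tau(\ev_\infty y^i)$.
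\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y$ be a normalised GUE matrix and write $\E\tr Y^{2k}=\mathrm{Cat}_k\,b_k$. The Harer--Zagier recursion \cite{HZ86} reads $b_{k+1}=b_k+\frac{k(k+1)}{4N^2}b_{k-1}$, with $b_0=b_1=1$. Hence $b_k\le(17/16)^k$ for $2k\le N$, and so $\E\tr Y^n\le3^n$ for $n\le N$.

Let $x^i\in\FF_{n_i}$ and $n=\sum n_i$. Only complete pairings survive the expectation, so
\begin{equation}\label{eq:wick}
\E\prod_i\tr\ev_Nx^i=\sum_{\pi\text{ complete}}N^{-2g(\pi)}(x^1\star\dots\star x^k)_\pi\;.
\end{equation}
Here $N^{-2g(\pi)}$, with $g(\pi)\in\mathbb N$, is the usual weight of $\pi$ in $\E\prod_i\tr Y^{n_i}$. By H\"older's inequality,
\begin{equation}\label{eq:count}
\sum_\pi N^{-2g(\pi)}\le\E\tr Y^n\le3^n\qquad(n\le N)\;.
\end{equation}
For $x\in\FF_n$ and $np\le N$, this gives $\E\|\ev_Nx\|^p\le N\,\E\tr\ev_N(xx^*)^{p/2}\le N3^{np}|x|^p$. The first claim follows.

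Suppose that $y$ is a finite sum of simple tensors. Undoing the Wick ordering and contracting the copies of $\mathsf c$, we can write $\ev_Ny$ as a fixed polynomial in finitely many $\xi_N(h)$, normalised traces of words in them, and $N^{-2}$. Define $\ev_\infty y$ by substituting $\xi_\infty$, $\tau$ and $0$. By \cite{HT05}, the norm and trace of any polynomial in independent GUE matrices converge to those of the same polynomial in free semicircular elements. Thus $\ev_\infty$ is well defined and multiplicative, and the stated convergence holds for such $y$. By \eqref{eq:dom} with $p=n_*$, the map $\ev_\infty$ is contractive and the convergence extends to $\FF$.

Let $\langle\,\cdot\,\rangle_g$ be the sum, over all lengths, of the coefficients in \eqref{eq:wick} with $g(\pi)=g$. Taking $N=n$ in \eqref{eq:count} shows that there are at most $n^{2g}3^n$ such pairings, and that
\[
\sum_{g(\pi)\ge h}N^{-2g(\pi)}\le(n/N)^{2h}3^n\qquad(n\le N)\;.
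\]
Since $\sup_nn^{2g}2^{-n}\le C^g(2g)!$, both bounds follow. Truncation changes each form by $O(\sup_{n>n_*}n^{2g}2^{-n})$, which is negligible. The second claim identifies the leading term.
\end{proof}

\section{Effective Forces and the Fixed-Point Map}\label{sec:fp}

\subsection{Effective Forces}

Let $K_\mu$ be the heat kernel of $\CL$ on the universal cover of $M$, multiplied by a fixed smooth cutoff function of $(t/\mu^2,\dist^2/\mu^2)$ that equals one near the origin and is supported in the unit ball. For $\mu\le\ell$, it defines an operator on $\R\times M$. Set $G_j=K_{\mu_j}-K_{\mu_{j+1}}$ and $G_{-1}=\chi\,(G-K_\ell)$. The smooth function $\chi$ of time equals one on $J$ and vanishes at distance one from $J$. Standard heat kernel bounds and \eqref{eq:decay} give, for every $q$ and uniformly in $S$,
\begin{equation}\label{eq:schauder}
|G_jf|_{q+2,\mu_j}\lesssim\mu_j^2\|f\|_{-q,\mu_j}\;,\qquad|G_{-1}f|_{q+2,\ell}\lesssim\|f\|_{-q,\ell}\;.
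\end{equation}

Fix a unital Banach algebra. A \emph{force} is a map
\[
F[\phi]=\mathbf 1_J\CN(\phi)+\mathbf 1_I\big(\eta+C_1(\phi)+C_2(\phi)\big)\;,
\]
where $\eta$ is a bounded function and the $C_P$ are bounded affine maps acting pointwise. We give $\eta$ noise weight $1$ and $C_P$ noise weight $2P$. The equation
\begin{equation}\label{eq:eff}
F_\mu[\phi]=F\big[\phi+K_\mu F_\mu[\phi]\big]
\end{equation}
has a unique solution as a formal series $\sum F_\mu^{n,m}(\phi,\dots,\phi)$, where $F_\mu^{n,m}$ is $m$-linear and has noise weight $n$. We call $n+m$ the total weight. The only term of total weight one is $\mathbf 1_I\eta$. By uniqueness,
\begin{equation}\label{eq:rg}
F_{\mu_j}[\phi]=F_{\mu_{j+1}}\big[\phi+G_jF_{\mu_j}[\phi]\big]\;.
\end{equation}
Let $F_j$ be the truncation of $F_{\mu_j}$ to $n+m\le11$. The \emph{size} of $(F_j)$ is the least $B$ such that, for these $n,m$ and all $\mu\in\{\mu_j\}$,
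\begin{equation}\label{eq:B}
\mu^3\|F_\mu^{n,m}(\phi_1,\dots,\phi_m)\|_{-q,\mu}\le B\mu^{7n/16}\prod_i\mu|\phi_i|_{q,\mu}\;.
\end{equation}
The integer $q$ is fixed in Section~\ref{sec:stoch}. The terms with $n=0$ satisfy \eqref{eq:B} with a constant independent of the algebra, since $K_\mu$ and $\nabla K_\mu$ have $L^1$ norms of order $\mu^2$ and $\mu$. An \emph{effective force} is a family $(F_j)$ of finite size that arises from a force, or a limit of such families in the norm given by \eqref{eq:B}.

\subsection{Fixed-Point Map}

For sequences $u=(\phi_j,w_j)_{j\ge0}$ of algebra-valued sections, define
\begin{align*}
\|u\|_\CX&=\sup_j\big(\mu_j^{5/8}|\phi_j|_{q,\mu_j}+\mu_j^{-3}|w_j|_{q,\mu_j}\big)\;,\\
\|u\|_\CY&=\sup_j\mu_j^{-1/16}\big(\mu_j^{5/8}|\phi_j|_{q+2,\mu_j}+\mu_j^{-3}|w_j|_{q+2,\mu_j}\big)\;.
\end{align*}
Set
\[
R_j=F_{j+1}\big[\phi_j+G_jF_j[\phi_j]+w_j\big]-F_j[\phi_j]\;,\qquad\zeta_j=\sum_{i\ge j}R_i\;,\qquad f_j=F_j[\phi_j]+\zeta_j\;,
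\]
and
\begin{equation}\label{eq:S}
\CS(u)_j=\Big(G_{-1}f_0+\sum_{0\le i<j}G_if_i\;,\ G_j\zeta_j\Big)\;.
\end{equation}

\begin{lemma}\label{lem:S}
The map $\CS\colon\CX\to\CY$ is a bounded polynomial of fixed degree, jointly in $u$ and the effective force. If the terms with $n\ge1$ have size at most $b\le1$, then for $\|u\|_\CX\le1$,
\[
\|\CS(u)\|_\CY\lesssim b+\|u\|_\CX^2\;,\qquad\|\CS'(u)\|_{\CX\to\CY}\lesssim b+\|u\|_\CX\;.
\]
\end{lemma}

\begin{proof}
Write $\mu=\mu_j$. By \eqref{eq:B} and \eqref{eq:schauder}, each term of $\mu^3R_j$ or $\mu^3F_j[\phi_j]$ is bounded in $\|\cdot\|_{-q,\mu}$ by a product. This product has a factor $\mu^{7/16}$ for each unit of noise weight, $\mu^{3/8}$ for each $\phi_j$, and $\mu^4$ for each $w_j$.

A term of $R_j$ that contains $w_j$ has at least one further factor. By \eqref{eq:rg}, the terms without $w_j$ cancel up to total weight $11$, and $12\cdot\frac38>4+\frac38$. Hence $R_j$ and $\zeta_j$ are $O(\mu^{11/8})$ in $\|\cdot\|_{-q,\mu}$, and $f_j$ is $O(\mu^{7/16-3})$. Applying \eqref{eq:schauder} bounds the two components of $\CS(u)_j$ by $\mu^{-9/16}$ and $\mu^{27/8}$, as required. Finally, every term without noise is at least quadratic in $u$.
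\end{proof}

At a fixed point, $\phi_{j+1}=\phi_j+G_jF_j[\phi_j]+w_j$. Therefore $f=f_j$ does not depend on $j$. It is supported in $J$, and $\phi_j$ converges as a distribution to
\begin{equation}\label{eq:X}
X=\phi_0+K_\ell f\;,\qquad\text{with } X=Gf\text{ on }J\;.
\end{equation}

\begin{lemma}\label{lem:reg}
Let $u$ be a fixed point. If $(F_j)$ arises from a force $F$, then $X$ and $\nabla X$ are bounded and $X=GF[X]$ on $J$. For any effective force, on any time interval at positive distance from $I$,
\begin{equation}\label{eq:point}
\sup\|X\|\lesssim1\;,\qquad\sup\|X-\phi_j\|\lesssim\mu_j\;.
\end{equation}
These constants depend on the effective force and on $u$ only through $\|u\|_\CX$.
\end{lemma}

\begin{proof}
Consider the first case. Suppose that $\|\phi_j\|\lesssim\mu_j^{-a}$ and $\|\nabla\phi_j\|\lesssim\mu_j^{-b}$, and put $e=\max(a+b,3a)$. If $e\le a+2$ and $e\le b+1$, induction on the total weight in \eqref{eq:eff} gives $\|F_j[\phi_j]\|\lesssim\mu_j^{-e}$. Then $\phi_{j+1}-\phi_j$ is $O(\mu_j^{2-e})$ and its gradient is $O(\mu_j^{1-e})$. Summing over $j$ improves $(a,b)$ successively as
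\[
(\tfrac58,\tfrac{13}8)\longmapsto(\tfrac14,\tfrac54)\longmapsto(0,\tfrac12)\longmapsto(0,0)\;.
\]
Thus $\phi_j$ and $\nabla\phi_j$ converge uniformly and \eqref{eq:point} holds. The terms of $F_j[\phi_j]$ that contain a kernel tend to zero, so $F_j[\phi_j]\to F[X]$. Since $\zeta_j\to0$, we get $f=F[X]$.

Away from $I$, only the terms with $n=0$ contribute once $j$ is large. The same argument then applies, if we shrink the interval slightly at each step.
\end{proof}

By \eqref{eq:X}, \eqref{eq:point} and Gr\"onwall's inequality, every observable is a H\"older continuous function of the restrictions of $u$ and $(F_j)$ to a bounded neighbourhood of its support.

\section{Stochastic Estimates}\label{sec:stoch}

\subsection{Diagrams and Counterterms}

A \emph{tree} is a rooted planar tree whose vertices are noises or monomials of the four types in Assumption~\ref{ass}. A monomial has one slot for each factor. Each slot is either joined to a child by an edge or left open, in which case we call it a \emph{leg}. A \emph{diagram} $\Gamma$ is a collection of $r$ trees, together with a complete pairing of their noises that makes it connected. We only need the finitely many diagrams with at most $42$ vertices.

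Place a space-time variable at each vertex. Attach to each edge the kernel $K_\mu$, or $\nabla K_\mu$ if its slot is differentiated, and to each pair the kernel $\langle\rho_z^\eps,\rho_{z'}^\eps\rangle$. A noise carries $\lambda\mathbf 1_I$, and a monomial carries its coefficient times $\mathbf 1_J$. Pushing the product forward to the positions of the roots and legs gives a tensor-valued measure, the \emph{bare value} of $\Gamma$.

Suppose that $\Gamma$ has $P$ pairs, $m$ legs of which $m'$ are differentiated, and $s$ vertices of type $XX$. Set $a=m+m'+s$. Let $\beta_e=1$ for a differentiated slot or edge, and $\beta_e=2$ otherwise. We define
\begin{equation}\label{eq:deg}
\deg\Gamma=\sum_{\text{edges}}\beta_e+D(r-1-P)=a+(4-d)P+(d-1)r-D\;.
\end{equation}
To check the second expression, let $k$ be the number of slots minus the number of monomials. Then $m+2P=k+r$, and the sum of $\beta_e$ over all slots is $3k+s$.

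Use normal coordinates and the radially parallel frame about a point of $M$. The geodesic reflection at this point preserves the components of all kernels and coefficients, except that $\nabla K_\mu$ changes sign. The number of differentiated edges has the parity of $a+r$. We call $\Gamma$ even or odd accordingly.

If $r\ge2$, then $P\ge r-1$ and $\deg\Gamma\ge a+3(r-2)+(P-r+1)$. From this and \eqref{eq:deg}, the diagrams of nonpositive degree are the following.
\begin{enumerate}
\item[(a)] A single monomial, or a single pair of noises. These have no edges and degree $0$.
\item[(b)] Diagrams with $r=1$, $P\ge1$ and $a=0$. These are odd and have no legs.
\item[(c)] Diagrams with $r=1$, $P\ge1$, $a=1$ and degree $-1$ or $0$. These are even, with $m'=0$ and $P\le2$. We call them \emph{divergent}.
\item[(d)] Diagrams with $r=1$, $P\ge1$, $a=2$ and degree $0$. These are odd.
\end{enumerate}

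A \emph{subdiagram} is a connected set of vertices of one tree whose noises are paired among themselves. Slots that are not filled within this set count as its legs. Given parallel tensors $c_\gamma$ indexed by the divergent diagrams, define $U_\mu^\Gamma$ by summing over all families of disjoint divergent subdiagrams of $\Gamma$. In each summand, every member $\gamma$ of the family is collapsed to a vertex carrying $c_\gamma\mathbf 1_I$, and we take the bare value of the result.

The measure $U_\mu^\Gamma$ has the parity of $\Gamma$. When $r=1$, we define its \emph{mass} at a root position $z$ by integrating out the legs in the radial frame. Reflection shows that odd diagrams have zero mass. In particular, $U_\mu^\Gamma=0$ in case (b). For even diagrams, the first spatial moments vanish and the mass is parallel in $x$. If $I=J=\R$, the mass is also independent of time, and we denote it by $b_\mu^\Gamma$.

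\begin{definition}\label{def:ct}
For divergent $\gamma$ of degree $0$, let $m_\gamma=\lambda^2m'_\gamma+\lambda^4m''_\gamma$, with fixed parallel tensors $m'_\gamma,m''_\gamma$. In degree $-1$, let $m_\gamma=0$. The constants $c_\gamma=c_\gamma^\eps$ are determined recursively by $b_\ell^\gamma=m_\gamma$. Let $e_\gamma\in\FF_{2P}$ have component $1$ at the pairing of $\gamma$ and no other component. We set
\[
C^\eps(y)=\sum_\gamma c_\gamma^\eps\,e_\gamma[y]\;,\qquad C_N^\eps(X)=\sum_\gamma c_\gamma^\eps\,\Xi_N(e_\gamma)[X]\;,
\]
where the argument is inserted at the leg of $\gamma$, if there is one.
\end{definition}

Since $P\le2$, the counterterm has the form $c_0+c_1X+c_2\tr X+N^{-2}(c_3+c_4X)$. For $N=\infty$, we replace $\tr$ by $\tau$ and drop the last term. The choice $m_\gamma=0$ is the BPHZ prescription. A divergent diagram of degree $0$ is never a proper subdiagram of another divergent diagram, so the $m_\gamma$ simply add a finite counterterm, which may be any expression $m_0+m_1X+m_2\tr X$ of order $\lambda^2$ or $\lambda^4$. We choose them to respect self-adjointness and the isometries of the equation.

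\subsection{Estimates on Diagrams}

Let $\|U\|_\mu$ be the supremum of $|U(\psi)|$ over test functions of all roots and legs that satisfy $|\psi|_{q_\Gamma,\mu}\le\mu^{-D}$ and vanish unless the first root lies in a given ball of radius $\mu$. As before, $\|U\|_\mu\lesssim\|U\|_\nu$ for $\nu\le\mu$. We allow each tree of a diagram to be complex conjugated, and to have its own mollification parameter in $[\eps/2,\eps]$.

\begin{proposition}\label{prop:diag}
There are integers $q_\Gamma$ such that, for all $\kappa\in(0,\frac12)$ and uniformly in $\eps\le\mu\le\ell$, in $I,J$ and in complex $|\lambda|\le1$,
\[
\|U_\mu^\Gamma\|_\mu\lesssim\mu^{\deg\Gamma-\kappa}\;,\qquad|c_\gamma^\eps|\lesssim\eps^{\deg\gamma-\kappa}\;.
\]
For the difference between two choices of mollification parameters, the first bound holds with an additional factor $(\eps/\mu)^{1/2}$.
\end{proposition}

\begin{proof}
We use induction on the number of edges, and increase $q_\Gamma$ as needed. Case (a) is immediate, since a pair kernel differs from a Dirac mass by $O(\eps/\mu)$ when tested at scale $\mu$. Case (b) is trivial. Write $\alpha=\deg\Gamma$, and note that $U_\mu$ is supported on configurations of diameter $O(\mu)$.

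\emph{The derivative.} Let $\dot U_\mu=\mu\partial_\mu U_\mu$. Cutting an edge $e$ creates a new root and a new leg. The families of divergent subdiagrams of $\Gamma$ to which $e$ is not internal are exactly the families of $\Gamma\setminus e$. Hence $\dot U_\mu^\Gamma$ is the sum over $e$ of $U_\mu^{\Gamma\setminus e}$, with the new root and leg joined by the kernel $\mu\partial_\mu K_\mu$ or its gradient. This kernel is smooth at scale $\mu$ and has size $\mu^{\beta_e-D}$, so we can absorb it in the test function.

If $\Gamma\setminus e$ is connected, its degree is $\alpha-\beta_e+D$. Otherwise its value is a tensor product of two diagrams whose degrees add up to $\alpha-\beta_e$, and the second root ranges over a volume $O(\mu^D)$. In both cases, the induction hypothesis gives
\begin{equation}\label{eq:dot}
\|\dot U_\mu\|_\mu\lesssim\mu^{\alpha-\kappa}\;.
\end{equation}

\emph{The initial scale.} At $\mu=\eps$ we take absolute values. Integrate along the edges and along $r-1$ pairs that connect the trees, and bound the other pair kernels by $C\eps^{-D}$. Together with the bounds on $c_\gamma$ for proper subdiagrams, this shows that every summand of $U_\eps$, except possibly $c_\Gamma$ itself, is $O(\eps^{\alpha-\kappa})$. If $\alpha\ge1$, we conclude from
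\begin{equation}\label{eq:int}
U_\mu=U_\eps+\int_\eps^\mu\dot U_\nu\,\frac{d\nu}\nu\;.
\end{equation}

\emph{Cases (c) and (d).} In case (d), $b_\mu=0$. In case (c), we integrate \eqref{eq:dot} for $I=J=\R$ downwards from $\ell$ and get $|b_\mu|\lesssim\mu^{\alpha-\kappa}$. At $\mu=\eps$ this bounds $c_\Gamma$, and hence all of $U_\eps$.

Let $V$ be either $\dot U_\nu$, or $U_\eps$ with $\nu=\eps$. Let $b_V$ be its mass when $I=J=\R$, and write $\delta_I(\psi)=\int\mathbf 1_I\,\psi(z,\dots,z)\,dz$. We claim that, for $\nu\le\mu$,
\begin{equation}\label{eq:taylor}
\|V-b_V\delta_I\|_\mu\lesssim(\nu/\mu)^{1-\alpha}\nu^{\alpha-\kappa}\;.
\end{equation}
Expand a test function in the legs about the root. We keep the constant term, and also the linear spatial terms if $\alpha=-1$. The linear terms do not contribute, by parity. Measured at scale $\nu$ near the diagonal, the remainder gains a factor $(\nu/\mu)^{1-\alpha}$.

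The constant term is integrated against the mass of $V$. This mass equals $b_V\mathbf 1_I$, except at times within $O(\nu^2)$ of an endpoint of $I$. When a ball of radius $\mu$ is divided into cells of size $\nu$, only a fraction $O(\nu^2/\mu^2)$ of the cells meets these times. Since $1-\alpha\le2$, this proves \eqref{eq:taylor}. Inserting it in \eqref{eq:int} yields $\|U_\mu-b_\mu\delta_I\|_\mu\lesssim\mu^{\alpha-\kappa}$, which closes the induction.

\emph{Differences.} By telescoping, \eqref{eq:dot} holds for differences with the factor $(\eps/\mu)^{1/2}$. At $\mu=\eps$ this factor equals one, and the difference of the $b_\ell$ vanishes. All upward integrations above have a margin of at least $\nu^{1-\kappa}$, so they preserve the factor. So does the downward integration.
\end{proof}

\subsection{Convergence of the Effective Forces}

Let $F^\eps$ be the force in $\FF$ with $\eta(z)=\lambda\rho_z^\eps\in\FF_1$ and counterterm $C^\eps$. Let $F_N^\eps$ be the right-hand side of \eqref{eq:main}. When $M$ is compact and $S<\infty$, we set $\Lambda=NS(1+\vol M)$.

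\begin{proposition}\label{prop:force}
For $q$ large enough, the effective forces of $F^\eps$ converge as $\eps\downarrow0$. Their terms with $n\ge1$ have size $O(|\lambda|)$, uniformly in $\eps$, $I$ and $J$. For fixed $N$ and $\Lambda<\infty$, the effective forces of $F_N^\eps$ converge in probability. The size $B_N$ of their limit satisfies $\|B_N\|_{L^{n_*}}\le\Lambda^C$.
\end{proposition}

\begin{proof}
Expand \eqref{eq:eff}, and replace each counterterm vertex by the tree that labels it. This writes $F_\mu^{n,m}$ as a sum over trees with $n$ noises and $m$ legs. For scalar sections $\psi_i$, the contribution of one tree to $F_\mu^{n,m}(\psi_1y^1,\dots,\psi_my^m)(\psi_0)$ has the form
\[
Z^\eps(\psi_0,\dots,\psi_m)[y^1,\dots,y^m]\;,\qquad Z^\eps\in\FF_n\;.
\]
In $\MN$, the same formula holds with $\Xi_N(Z^\eps)$ in place of $Z^\eps$. Take $\psi_0$ as in the definition of $\|\cdot\|_{-q_0,\mu}$ and $|\psi_i|_{q_0,\mu}\le1$, where $q_0=1+\max q_\Gamma$.

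Let $\mu\ge\eps$. If $\pi$ is complete, $Z^\eps_\pi$ is the value of a diagram with $r=1$ and $P=n/2$. Otherwise, $\|Z_\pi^\eps\|^2$ is the value of the diagram formed by two copies of the tree, each paired by $\pi$, in which every unpaired noise is joined to its twin. This diagram has $r=2$ and $P=n$. Each differentiated leg costs $\mu^{-1}$, and the second copy of $\psi_0$ costs $\mu^{-D}$. In both cases, \eqref{eq:deg} and Proposition~\ref{prop:diag} give
\begin{equation}\label{eq:Z}
|Z^\eps|\lesssim\mu^{m+\frac n2-3-\frac1{64}}\;,\qquad|Z^\eps-Z^{\eps'}|\lesssim(\eps/\mu)^{\frac1{64}}\mu^{m+\frac n2-3-\frac1{64}}
\end{equation}
for $\eps'\in[\eps/2,\eps]$. For $\mu<\eps$, these bounds follow by taking absolute values, using $\|\rho_z^\eps\|\lesssim\mu^{-5/2}$ and the bound on $c_\gamma^\eps$. Summing dyadically in $\eps$, we see that $Z^\eps$ converges, with a factor $\mu^{1/32}$ to spare in \eqref{eq:B} when $n\ge1$.

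Now cover space-time by balls of radius $\mu$. On a fixed enlargement of each ball, multiply all the arguments by a cutoff and expand them in Fourier series in rescaled coordinates. The $k$th coefficient of $\phi$ has norm $O(\langle k\rangle^{-q/2}|\phi|_{q,\mu})$, while the $k$th mode has $|\cdot|_{q_0,\mu}$ norm $O(\langle k\rangle^{q_0})$. We fix $q$ so large that these series converge absolutely. In $\FF$, the bound \eqref{eq:B} and the convergence then follow from \eqref{eq:insert} and \eqref{eq:Z}. The terms with $n\ge1$ are polynomials in $\lambda$ that vanish at zero, which gives the factor $|\lambda|$.

In $\MN$, we bound an insertion by the sum of the moduli of the $N^{2n}$ entries of $\Xi_N(Z)$. By Gaussian hypercontractivity, each entry has $L^p$ norm $O(p^{n/2}|Z|)$. At scale $\mu_j$, only $O(\Lambda\mu_j^{-D})$ balls contribute. Replacing the supremum over balls and scales by a sum, we obtain
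\[
\E B_N^p\le(Np)^{Cp}\,\Lambda\sum_j\mu_j^{p/32-D}\;.
\]
We take $p=n_*$. The same estimate for differences proves the convergence.
\end{proof}

\section{The Master Field}\label{sec:master}

Let $\CS^\eps$ and $\CS$ be the maps \eqref{eq:S} over $\FF$ for $\eps>0$ and $\eps=0$. By Lemma~\ref{lem:S} and Proposition~\ref{prop:force}, we can choose a small ball in $\CX$, and then $\lambda_0$, such that these maps preserve the ball and have derivative of norm at most $\frac12$ on it. This holds for all complex $|\lambda|\le\lambda_0$ and all $I,J$. The fixed points $u^\eps$ converge to the fixed point $u$ of $\CS$, which is analytic in $\lambda$. We write $\mathbf O_S\in\FF$ for the value of an observable at $u$.

\begin{lemma}\label{lem:loc}
Consider two such fixed-point problems on $\R\times M$. Suppose that their effective forces and cutoffs $\chi$ agree wherever $\mathsf d(z):=|t-t_*|+\dist(x,x_*)\le R$. Then their values on a fixed observable located near $(t_*,x_*)$ differ by $O(e^{-cR})$.
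\end{lemma}

\begin{proof}
Insert the weight $e^{-\theta\mathsf d(z)}$ in the suprema that define the norm of $\CX$. All operations in \eqref{eq:S} have bounded range, except $G_{-1}$, which is bounded for the weighted norms by \eqref{eq:decay}. The proof of Lemma~\ref{lem:S}, with the weight placed on one argument, shows that $\CS$ is a contraction in the weighted norm too, after shrinking the ball and $\lambda_0$. At any point of the ball, the two maps differ by $O(e^{-\theta R})$ in this norm. Hence so do their fixed points. We conclude by the H\"older continuity of observables.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
By Lemma~\ref{lem:reg}, $u^\eps$ gives a bounded mild solution in $\FF$. The homomorphism $\ev_\infty$ maps $\rho_z^\eps$ to $\xi_\infty^\eps(z)$. By \eqref{eq:evins} and Proposition~\ref{prop:ev}, it also intertwines $C^\eps$ with $C_\infty^\eps$. It therefore maps this solution to a solution of the free equation, whose observables converge in norm to $O_{\infty,S}=\ev_\infty\mathbf O_S$.

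Time translations and isometries act orthogonally on $\hh$. They thus act by isometric automorphisms on $\FF$ and by trace-preserving automorphisms on $\CA$. Uniqueness of the fixed point gives the stated invariance. Since all kernels are causal, the Picard iterates for $I=\R$ and for $I=(-\infty,0]$ agree for $t<0$. Finally, Lemma~\ref{lem:loc} gives
\begin{equation}\label{eq:Sinf}
\|\mathbf O_S-\mathbf O_\infty\|\lesssim e^{-cS}\;.\qedhere
\end{equation}
\end{proof}

\section{The Dynamic at Finite $N$}\label{sec:finite}

We now assume that $S,\vol M\le\exp(N^{1/5})$, so that $\log\Lambda=o(n_*)$. Let $\CS_N$ be the map \eqref{eq:S} over $\MN$ for $\eps=0$. All values of $\CS$ and $\CS_N$ are supported in $|t|\le S+1$.

\begin{lemma}\label{lem:kolm}
Let $y\in\CY(\FF)$ be supported in $|t|\le S+2$, with lengths between $n_0$ and $Cn_*^2$. Then
\[
\|\ev_Ny\|_{L^{n_*}(\Omega;\CX)}\lesssim2^{-n_0}\|y\|_\CY\;.
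\]
\end{lemma}

\begin{proof}
Let $p=n_*$. Since $Cn_*^2p\le N$, we can apply \eqref{eq:dom} to the derivatives of $y$ at each point. Use the Sobolev embedding $W^{1,p}\subset L^\infty$ on each rescaled ball of radius $\mu_j$, and sum over balls and scales. This gives
\[
\E\|\ev_Ny\|_\CX^p\le\big(C2^{-n_0}\|y\|_\CY\big)^p\,\Lambda\sum_j\mu_j^{p/16-D}\;,
\]
and $\Lambda^{1/p}$ is bounded.
\end{proof}

By \eqref{eq:evins} and the series in the proof of Proposition~\ref{prop:force}, $\ev_N$ almost surely intertwines $\CS$ with $\CS_N$ on such elements. The same holds for their derivatives.

\subsection{Newton's Method}

Recall that $\bar u$ is the truncation of $u$ to lengths at most $n_*$, and set $V=\ev_N\bar u$.

\begin{proposition}\label{prop:newton}
On an event $\Omega_N$ with $\mathbf P(\Omega_N^c)\le\Lambda^Ce^{-n_*}$, one has $\|V\|_\CX\lesssim1$ and $B_N\le\Lambda^C$, and $\CS_N$ has a fixed point $u_N$ with
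\[
\|u_N-V\|_\CX\le\Lambda^C2^{-n_*}\;.
\]
Moreover, $1-\CS_N'(u_N)$ is invertible on $\CX$.
\end{proposition}

\begin{proof}
We will use at most $\Lambda^C$ bounds in $L^{n_*}$. By Markov's inequality, they all hold pathwise, up to a factor $e$, on an event of the stated probability. On this event $\|V\|_\CX\lesssim1$ and $B_N\le\Lambda^C$. By Lemma~\ref{lem:S}, the first two derivatives of $\CS_N\colon\CX\to\CY$ are then bounded by $\Lambda^C$ on the unit ball about $V$.

\emph{The residual.} Since $\CS$ does not decrease lengths, $\CS(\bar u)-\bar u$ only has components of lengths in $(n_*,Cn_*]$. Its $\CY$ norm is bounded, so Lemma~\ref{lem:kolm} gives
\begin{equation}\label{eq:res}
\|\CS_N(V)-V\|_\CX\lesssim2^{-n_*}\;.
\end{equation}

\emph{Powers of the linearisation on fixed vectors.} Let $T=\CS'(\bar u)$ and $T_N=\CS_N'(V)$. Truncation is contractive, so $\|T\|_{\CX\to\CX}\le\frac12$ and $\|T\|_{\CX\to\CY}\lesssim1$. Enlarge $\hh$ by a unit vector $h$ orthogonal to the noise. Let $\varphi$ be a scalar sequence with one nonzero component, which is smooth and compactly supported. For $1\le k\le n_*$, the element $T^k(\varphi h)$ has length at most $Cn_*^2$ and $\CY$ norm $O(2^{-k}\|\varphi\|_\CX)$. Hence
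\[
\|T_N^k(\varphi\,\xi_N(h))\|_{L^{n_*}(\Omega;\CX)}\lesssim2^{-k}\|\varphi\|_\CX\;.
\]
Write $\xi_N(h)=N^{-1/2}\sum_\alpha\mathsf g_\alpha E_\alpha$, where $(E_\alpha)$ is an orthonormal basis of the Hermitian matrices. The standard Gaussians $\mathsf g_\alpha$ are independent of $T_N$. Multiplying by $\mathsf g_\alpha$ and integrating out $\xi_N(h)$, we find
\begin{equation}\label{eq:probe}
\|T_N^k(\varphi E_\alpha)\|_{L^{n_*}(\Omega;\CX)}\lesssim N^{1/2}2^{-k}\|\varphi\|_\CX\;.
\end{equation}
This also holds trivially for $k=0$.

\emph{From fixed vectors to operator norms.} For $\delta>0$, we define a finite rank map $\Pi$ on sequences supported in $|t|\le S+1$. It discards the components with $\mu_j<\delta^{1/2}$. It replaces each remaining component by its Taylor polynomials of parabolic degree $q$ at the points of a $\delta$-net, glued by a partition of unity. Taylor's formula and the definition of $\CY$ give $\|1-\Pi\|_{\CY\to\CX}\lesssim\delta^{1/32}$. We can therefore take $\delta$ to be a fixed negative power of $\Lambda$ such that $\|(1-\Pi)T_N\|\le\frac14$.

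The range of $\Pi$ is spanned by at most $\Lambda^C$ deterministic vectors $\varphi E_\alpha$. Their norms, and those of the coefficient functionals, are at most $\Lambda^C$. Applying \eqref{eq:probe} to each of them gives $\|T_N^k\Pi T_N\|\le\Lambda^C2^{-k}$. Consequently,
\[
\|T_N^{k+1}\|\le\|T_N^k\Pi T_N\|+\|T_N^k(1-\Pi)T_N\|\le\Lambda^C2^{-k}+\tfrac14\|T_N^k\|\;.
\]
By induction, $\|T_N^k\|\le4\Lambda^C2^{-k}$ for $k\le n_*$. In particular, $\|T_N^{n_*}\|\le\frac12$, and thus $\|(1-T_N)^{-1}\|\le16\Lambda^C$.

\emph{Conclusion.} By \eqref{eq:res} and the bound on $\CS_N''$, the map
\[
y\longmapsto(1-T_N)^{-1}\big(\CS_N(V+y)-V-T_Ny\big)
\]
is a contraction on a ball of radius $\Lambda^C2^{-n_*}$. Its fixed point is $u_N-V$. The last claim follows because $\|\CS_N'(u_N)-T_N\|\le\Lambda^C2^{-n_*}$.
\end{proof}

\subsection{Convergence of Observables}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)--(5)]
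Fix $N$. By Proposition~\ref{prop:force}, the polynomial maps $\CS_N^\eps$ converge to $\CS_N$ in probability. On $\Omega_N$, the implicit function theorem gives fixed points that converge to $u_N$. By Lemma~\ref{lem:reg}, they describe the classical solutions of \eqref{eq:main}. This proves (2).

Write $Y\sim y$ if $\mathbf 1_{\Omega_N}(Y-\ev_N\bar y)$ is $O(e^{-cn_*})$ in $L^{kn_*}(\Omega;\MN)$ for every fixed $k$. We claim that
\begin{equation}\label{eq:sim}
O_{N,S}\sim\mathbf O_S\;.
\end{equation}
The element $\bar y\,\bar y'-\overline{yy'}$ only has lengths in $(n_*,2n_*]$. By \eqref{eq:dom} and H\"older's inequality, the relation $\sim$ is therefore compatible with sums and products. It remains to check the generators.
\begin{itemize}
\item By \eqref{eq:X}, a smeared field is a polynomial in the fixed point, with Lipschitz constant at most $\Lambda^C$ near $V$. We may thus replace $u_N$ by $V$. The same polynomial evaluated at $\bar u$ has length at most $Cn_*$, and agrees with its value at $u$ in lengths up to $n_*$.
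\item For point values, use \eqref{eq:point} in both algebras to replace $X$ by $\phi_j$, with $j=n_*/2$. The $\phi_j$ components of $u_N$ and $V$ differ by at most $\mu_j^{-5/8}\Lambda^C2^{-n_*}$. This estimate is uniform in $x$.
\item A holonomy solves $\dot y=ya$, where $a$ is the connection evaluated on the tangent of the path. By the previous point, $\ev_N\bar y$ solves the matrix equation up to an error $O(e^{-cn_*})$ in $L^{kn_*}$. The matrix coefficient is bounded on $\Omega_N$ by \eqref{eq:point}, so Gr\"onwall's inequality applies.
\end{itemize}
Parts (3) and (4) now follow from \eqref{eq:sim}, \eqref{eq:Sinf} and Proposition~\ref{prop:ev}, with $W_g=\langle\mathbf O^1_\infty,\dots,\mathbf O^k_\infty\rangle_g$.

For (5), let $Q$ be the set of space-time points at spatial distance at most $R/2$ from the support of $O$. Consider the following isometries from the $L^2$ space of the noise into two copies of itself:
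\[
\iota_0f=(f,0)\;,\qquad\iota_1f=(\mathbf 1_Qf,\mathbf 1_{Q^c}f)\;,\qquad\iota_2f=(\mathbf 1_{Q^c}f,\mathbf 1_Qf)\;.
\]
They induce isometric homomorphisms of the algebras $\FF$. The kernels $Z$ are supported within distance one of the root. Hence the images of the effective force under $\iota_0$ and $\iota_1$ agree well inside $Q$, and those under $\iota_0$ and $\iota_2$ agree well outside $Q$. By Lemma~\ref{lem:loc},
\[
\|\iota_0\mathbf O_S-\iota_1\mathbf O_S\|+\|\iota_0\mathbf O'_S-\iota_2\mathbf O'_S\|\lesssim e^{-cR}\;.
\]
The ranges of $\iota_1$ and $\iota_2$ are orthogonal. The evaluations of $\iota_1\mathbf O_S$ and $\iota_2\mathbf O'_S$ are therefore free for $N=\infty$, and those of their truncations are independent for finite $N$. The first bound follows at once. For the second, use \eqref{eq:sim} together with
\[
|\mathrm{Cov}(\tr\ev_N\bar y,\tr\ev_N\bar y')|\lesssim N^{-2}\|y\|\|y'\|\;,
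\]
which follows from Proposition~\ref{prop:ev} with $h=1$.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Yang--Mills on the Sphere}

\begin{proof}[Proof of Theorem~\ref{thm:YM}]
The drift in \eqref{eq:YM} has components
\[
(\CL A)_i+\big[A^j,2\nabla_jA_i-\nabla_iA_j+[A_j,A_i]\big]\;,\qquad\CL=-(d^*d+dd^*)=\nabla^j\nabla_j-(d-1)\;.
\]
For $X=-iA$, the nonlinearity has the form required in Assumption~\ref{ass}. The heat kernel of $\nabla^j\nabla_j$ is dominated by the scalar heat kernel, so $\int|G_t(x,y)|\,dy\lesssim e^{-(d-1)t}$. As the sphere is compact, \eqref{eq:decay} holds and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{The Yang--Mills--Higgs Model}

\begin{proof}[Proof of Theorem~\ref{thm:YMH}]
Write $Y^{\rm a}=(Y-Y^*)/2$. The drift in \eqref{eq:YMH} is
\[
\Big(-d_A^*F_A-\big((d_A\Phi)\Phi^*\big)^{\rm a}-d_A\omega\;,\ \ -d_A^*d_A\Phi-\beta\Phi(\Phi^*\Phi-v^2)+\omega\Phi\Big)\;.
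\]
It vanishes at $(0,v)$. In its linearisation, the mixed terms $v\,d\sigma'$ and $v\,d^*A$ cancel. What remains is $\Delta-v^2$ on $A$ and $\sigma'$, and $\Delta-2\beta v^2$ on $\sigma$. The other terms are quadratic with at most one derivative, or cubic with none. Assumption~\ref{ass} therefore holds on $\R^d$ and on the tori, uniformly in $L\ge1$.

Lift the problem on the torus periodically to $\R^d$, and identify its noise space with the functions supported in $\R\times[-L/2,L/2)^d$. Its effective force agrees with that of $\R^d$ for $|x|\le L/2-1$. By Lemma~\ref{lem:loc}, the two versions of $\mathbf O_S$ differ by $O(e^{-cL})$ in $\FF$. The statements on the joint limit now follow from \eqref{eq:sim}, \eqref{eq:Sinf} and Proposition~\ref{prop:ev}.

Finally, let $G_\sigma=(\partial_t-\Delta+2\beta v^2)^{-1}$, and let $\Psi$ be $G_\sigma$ applied to the $\sigma$ component of the free noise. Then $\sigma=\lambda\Psi+O(\lambda^2)$. The only quadratic term in the equation for $\sigma$ that involves $\sigma$ alone is $-3\beta v\sigma^2$. Since the components of the noise are free, the third cumulant of $\sigma(\psi)$ equals
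\[
-9\beta v\lambda^4\int(G_\sigma^*\psi)(z)\,\tau\big(\Psi(\psi)\Psi(z)\big)^2\,dz+O(\lambda^5)\;.
\]
The integral is positive when $\psi\ge0$ and $\psi\ne0$. Hence $\sigma(\psi)$ is not semicircular for small $\lambda\ne0$.
\end{proof}

\begin{thebibliography}{CCHS24}
\small
\bibitem[BCHZ26]{BCHZ26} B.~Bringmann, S.~Cao, M.~Hairer and W.~Zhao. Construction of the 2D non-Abelian Yang--Mills--Higgs measure via stochastic quantisation. arXiv:2611.03640.
\bibitem[CC24]{CC24} S.~Cao and S.~Chatterjee. A state space for 3D Euclidean Yang--Mills theories. \emph{Comm. Math. Phys.} 405 (2024).
\bibitem[CCHS22]{CCHS22} A.~Chandra, I.~Chevyrev, M.~Hairer and H.~Shen. Langevin dynamic for the 2D Yang--Mills measure. \emph{Publ. Math. IH\'ES} 136 (2022).
\bibitem[CCHS24]{CCHS24} A.~Chandra, I.~Chevyrev, M.~Hairer and H.~Shen. Stochastic quantisation of Yang--Mills--Higgs in 3D. \emph{Invent. Math.} 237 (2024).
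\bibitem[Cha19]{Cha19} S.~Chatterjee. Rigorous solution of strongly coupled $SO(N)$ lattice gauge theory in the large $N$ limit. \emph{Comm. Math. Phys.} 366 (2019).
\bibitem[Che22]{Che22} I.~Chevyrev. Stochastic quantization of Yang--Mills. \emph{J. Math. Phys.} 63 (2022).
\bibitem[CHP25]{CHP25} A.~Chandra, M.~Hairer and M.~Peev. Noncommutative regularity structures. arXiv preprint, September 2025.
\bibitem[CS26]{CS26} I.~Chevyrev and H.~Shen. Uniqueness of gauge covariant renormalisation of stochastic 3D Yang--Mills--Higgs. \emph{Arch. Ration. Mech. Anal.} 250 (2026).
\bibitem[Dah26]{Dah26} A.~Dahlqvist. Large $N$ limit of Wilson loops on orientable closed surfaces in the light of Koike--Schur--Weyl duality and spin networks. arXiv:2603.11374.
\bibitem[DH23]{DH23} Y.~Deng and Z.~Hani. Full derivation of the wave kinetic equation. \emph{Invent. Math.} 233 (2023).
\bibitem[DN20]{DN20} A.~Dahlqvist and J.~Norris. Yang--Mills measure and the master field on the sphere. \emph{Comm. Math. Phys.} 377 (2020).
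\bibitem[Dou95]{Dou95} M.~R.~Douglas. Stochastic master fields. \emph{Phys. Lett. B} 344 (1995). arXiv:hep-th/9411025.
\bibitem[Duc21]{Duc21} P.~Duch. Flow equation approach to singular stochastic PDEs. arXiv:2109.11380.
\bibitem[GH83]{GH83} J.~Greensite and M.~B.~Halpern. Quenched master fields. \emph{Nucl. Phys. B} 211 (1983).
\bibitem[GS09]{GS09} A.~Guionnet and D.~Shlyakhtenko. Free diffusions and matrix models with strictly convex interaction. \emph{Geom. Funct. Anal.} 18 (2009).
\bibitem[HT05]{HT05} U.~Haagerup and S.~Thorbj{\o}rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group. \emph{Ann. of Math.} 162 (2005).
\bibitem[HZ86]{HZ86} J.~Harer and D.~Zagier. The Euler characteristic of the moduli space of curves. \emph{Invent. Math.} 85 (1986).
\bibitem[Kup16]{Kup16} A.~Kupiainen. Renormalization group and stochastic PDEs. \emph{Ann. Henri Poincar\'e} 17 (2016).
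\bibitem[Lem26]{Lem26} T.~Lemoine. The heat-kernel master field on $\mathbb Z^d$ at strong coupling. arXiv:2606.28945.
\bibitem[L\'ev17]{Lev17} T.~L\'evy. The master field on the plane. \emph{Ast\'erisque} 388 (2017).
\bibitem[L\"us10]{Lus10} M.~L\"uscher. Properties and uses of the Wilson flow in lattice QCD. \emph{JHEP} 08 (2010), 071.
\bibitem[NN06]{NN06} R.~Narayanan and H.~Neuberger. Infinite $N$ phase transitions in continuum Wilson loop operators. \emph{JHEP} 03 (2006), 064.
\bibitem[Pol84]{Pol84} J.~Polchinski. Renormalization and effective Lagrangians. \emph{Nucl. Phys. B} 231 (1984).
\bibitem[Riv84]{Riv84} V.~Rivasseau. Construction and Borel summability of planar 4-dimensional Euclidean field theory. \emph{Comm. Math. Phys.} 95 (1984).
\bibitem[SSZZ22]{SSZZ22} H.~Shen, S.~Smith, R.~Zhu and X.~Zhu. Large $N$ limit of the $O(N)$ linear sigma model via stochastic quantization. \emph{Ann. Probab.} 50 (2022).
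\bibitem[SZZ23]{SZZ23} H.~Shen, R.~Zhu and X.~Zhu. A stochastic analysis approach to lattice Yang--Mills at strong coupling. \emph{Comm. Math. Phys.} 400 (2023).
\bibitem[tH74]{tH74} G.~'t~Hooft. A planar diagram theory for strong interactions. \emph{Nucl. Phys. B} 72 (1974).
\bibitem[tH82]{tH82} G.~'t~Hooft. On the convergence of planar diagram expansions. \emph{Comm. Math. Phys.} 86 (1982).
\bibitem[WY26]{WY26} J.~Wei and Z.~Yin. Matrix approximation of free stochastic differential equations. arXiv:2612.18397.
\end{thebibliography}

\end{document}
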